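\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref,fullpage}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mk}{\mathcal{M}}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Aut}{Aut}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{Hyperbolic groups and the well-ordering of speeds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The speeds of simple random walks on the Cayley graphs of bounded degree of a non-elementary hyperbolic group are shown to form a well-ordered set. Each speed comes from finitely many generating sets, up to automorphism. We also prove that the speed on an acylindrically hyperbolic group drops strictly in every quotient by an infinite normal subgroup.

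\noindent{\bf MSC classes:} 20F67, 20F65, 60B15, 60G50
\end{abstract}
\maketitle

\section{Introduction}

A Cayley graph has two basic large-scale rates: the exponential growth rate of its balls and the speed of its simple random walk. Given a group $H$ with a finite symmetric generating set $S$, the \emph{speed} is
\[
\ell(H,S):=\lim_{n\to\infty}\frac{\E|W_n|_S}{n},
\]
where $(W_n)$ is the simple random walk and $|\cdot|_S$ is the word length. Both rates depend on $S$.

K. Fujiwara and Z. Sela discovered that the growth rates of a hyperbolic group form a well-ordered set \cite{FS}. Moreover, in the non-elementary case each rate comes from finitely many generating sets, up to automorphism. This parallels the J{\o}rgensen--Thurston theorem on volumes of hyperbolic 3-manifolds. One can ask whether speeds behave in the same way. As far as we know, this was unknown even for free groups. We answer the question affirmatively.

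\begin{theorem}\label{thm:main}
Let $\Gamma$ be a non-elementary hyperbolic group and let $d\ge1$. Then
\[
\{\ell(\Gamma,S): \textrm{$S$ is a symmetric generating set of $\Gamma$ and $\#S\le d$}\}
\]
is a well-ordered subset of $\mathbb{R}$. Each of its values is attained by finitely many such $S$, up to $\Aut(\Gamma)$.
\end{theorem}

In particular, some Cayley graph of degree at most $d$ is slowest, provided there is one of such degree. The degree bound cannot be dropped. For $S_n=\{x^{\pm1},\dots,x^{\pm n},y^{\pm1}\}$ in $F_2=\langle x,y\rangle$, the walk takes on average $n$ steps between two letters $y^{\pm1}$, and their product has expected word length $O(\sqrt n)$. Hence $0<\ell(F_2,S_n)=O(n^{-1/2})$.

We prove a more general statement, which allows subgroups, biased walks and acylindrical actions. Let $F$ be the free group of rank $k$. The basis elements and their inverses are called \emph{letters}. Fix a probability measure $\mu$ on the letters that charges each of them. A homomorphism $f:F\to\Gamma$, or \emph{marking}, equips $H_f:=f(F)$ with a word length $|\cdot|_f$ and with a random walk driven by $f_*\mu$. We denote the resulting speed by $\ell(f)$. It depends only on $\ker f$.

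Recall that $\Gamma$ is \emph{equationally noetherian} if every system of equations in finitely many variables has the same solutions in $\Gamma$ as a finite subsystem.

\begin{thm}\label{thm:general}
Let $\Gamma$ be an equationally noetherian group acting acylindrically on a hyperbolic graph $X$. Fix $k$, $\mu$ and $M_0$. Let $\Mk$ be the set of markings $f:F\to\Gamma$ such that $H_f$ is not virtually cyclic and contains a loxodromic element $a$ with $|a|_f\le M_0$. Then $\{\ell(f):f\in\Mk\}$ is well-ordered. Moreover, the markings in $\Mk$ of any given speed have only finitely many kernels.
\end{thm}

These hypotheses follow Fujiwara's extension of \cite{FS} to acylindrical actions \cite[Theorem 1.1]{Fuj}. They cover all non-elementary subgroups of a hyperbolic group simultaneously. They also cover the generating sets of non-elementary relatively hyperbolic groups with finitely generated, equationally noetherian peripheral subgroups, such as rank-one lattices (see \cite{Fuj}, \cite{GH}). Mapping class groups satisfy the geometric hypotheses by \cite{Bow} and \cite{Man}, so the theorem applies to their equationally noetherian subgroups as well.

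The finiteness assertion rests on the following result.

\begin{thm}\label{thm:tight}
Let $G$ be an acylindrically hyperbolic group, and let $\nu$ be a probability measure whose support is a finite symmetric generating set $S$. Let $N$ be an infinite normal subgroup of $G$. Then the speed of the projected walk on $G/N$, with respect to the image of $S$, is strictly smaller than the speed of the $\nu$-random walk on $G$.
\end{thm}

Asymptotic entropy drops strictly in quotients by non-amenable normal subgroups. M. Kassabov and I. Pak record the corresponding inequality for speed as open \cite[Conjecture 6.5]{KP}. Theorem \ref{thm:tight} gives it for acylindrically hyperbolic groups. For the analogous property of growth rates, called growth tightness, see the work of L. Ding and W. Yang \cite{DY}.

\subsection{Comparison with growth rates}

Fujiwara and Sela argue as follows. A sequence of markings $f_i$ subconverges to a limit group $L$, and almost all $f_i$ factor through $L$. Their growth rates are therefore at most that of $L$. The main step is to show that they converge to that of $L$, which rules out a strictly decreasing sequence.

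This main step is false for speeds in the setting of Theorem \ref{thm:general}.

\begin{ex}\label{ex:jump}
Let $\Gamma=F_2=\langle x,y\rangle$. Choose retractions $r_i:F_3=\langle x,y,z\rangle\to\Gamma$ such that each non-trivial element survives for all large $i$; it is classical that these exist. Put $x'=zxz^{-1}$ and $y'=zyz^{-1}$. The elements $x,y,x',y',z^2$ form a basis of a subgroup $L$ of index two in $F_3$. Mark $L$ by
\[
(x,\ y,\ x',\ y',\ z^2,\ x^2),
\]
and let $f_i$ be the composition with $r_i$. The markings $f_i$ are onto $\Gamma$ and converge to $L$. Let $\mu(x')=19/20$. The exponent sum of $x'$ shows that the speed in $L$ is at least $9/10$.

The map $u\mapsto z^{-1}uz$ sends $x'$ to $x$, and every other letter to a word of length at most $4$. Recall that $x^2$ is a letter. So a word of length $n$ with $n_0$ letters other than $x'$ is sent to an element of length at most $n/2+5n_0+1$. In $\Gamma$ this map is conjugation by a fixed element, and it changes word lengths by a bounded amount. Hence $\ell(f_i)\le3/4$ for every $i$.
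\end{ex}

Here a path pays once for travelling to $r_i(z)$, and afterwards runs parallel to the walk at a lower cost. The limit group does not see this route, because $|r_i(z)|_{f_i}\to\infty$.

We show that such parallel routes account for every failure of continuity. The offset between the walk and a word geodesic need not have uniformly bounded \emph{length}, but it usually lies in a set of uniformly bounded \emph{cardinality} (Proposition \ref{prop:track}). It follows that the limit of the speeds is the least speed of a parallel route (Proposition \ref{prop:limit}). This minimum is attained, and an optimal route is already available in almost every $H_{f_i}$. That replaces continuity in the argument above.

\subsection{Related work on random walks}

Fujiwara and R. Tanaka recently studied the drift of random walks with varying support, measured in a \emph{fixed} hyperbolic space \cite{FT}. They bound it from below by a multiple of the joint minimal displacement, and obtain a gap at zero. In our problem the metric varies together with the walk. We also need uniform Schottky sets and uniform linear progress, and the versions proved below are variants of theirs. Schottky sets in this sense go back to \cite{BMSS} and \cite{Gou}. Ours also have uniformly finite coarse stabilizers, a feature close to that of the separators in \cite{FS} and \cite{Fuj}.

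For one fixed generating set, P. Mathieu and A. Sisto showed that random walks stay close to word geodesics \cite{MS}. The geometric reason is Sisto's geometric separation lemma \cite{Sis}. I. Choi's version \cite[Lemma 3.1, Proposition 3.2]{Choi} says that two paths of linear length which cross linearly many common WPD segments must come close to each other. We use this pigeonhole argument in Proposition \ref{prop:track} and Lemma \ref{lem:regular}. Its distance bound depends on the generating set, which is why Proposition \ref{prop:track} bounds cardinalities instead.

\subsection{Open questions}

The example following Theorem \ref{thm:main} no longer applies if the walk runs in continuous time with rate one on each edge.

\begin{question}
For a hyperbolic group $\Gamma$, do the numbers $\#S\cdot\ell(\Gamma,S)$ form a well-ordered set when $S$ ranges over all finite symmetric generating sets?
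\end{question}

By Theorem \ref{thm:main}, it would suffice to show that they tend to infinity with $\#S$ when $\Gamma$ is non-elementary.

\begin{question}
What is the order type of the set in Theorem \ref{thm:main}?
\end{question}

\subsection{Plan}

Section \ref{sec:prelim} contains preliminaries. In Sections \ref{sec:barrier} and \ref{sec:track} we establish estimates that are uniform over $\Mk$. Theorem \ref{thm:tight} is proved in Section \ref{sec:tight}, and Theorems \ref{thm:main} and \ref{thm:general} in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

See \cite{BH} for background on hyperbolic spaces. The Gromov product is
\[
(x,y)_w:=\tfrac12\big[d(w,x)+d(w,y)-d(x,y)\big].
\]
Throughout, $\delta\ge1$. A geodesic space is \emph{$\delta$-hyperbolic} if its triangles are $\delta$-slim and
\begin{equation}\label{eq:four}
(x,z)_w\ge\min\{(x,y)_w,(y,z)_w\}-\delta
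\end{equation}
for all $x,y,z,w$. Then $(x,y)_w\le d(w,[x,y])\le(x,y)_w+2\delta$. Dividing the metric by a number $\Lambda\ge1$ preserves $\delta$-hyperbolicity. For a group of isometries we write
\[
\Stab_C(x,y):=\{g: d(x,gx)\le C\ \textrm{and}\ d(y,gy)\le C\}.
\]

Facts \ref{fact:cross}--\ref{fact:count} concern a $\delta$-hyperbolic space $X$. Given a geodesic $\sigma:[0,D]\to X$ from $x$ to $y$, the \emph{level} of a point $z$ is $\vartheta(z):=(z,y)_x\in[0,D]$. The level is $1$-Lipschitz, and $\vartheta(\sigma(r))=r$.

\begin{fact}\label{fact:cross}
If $\vartheta(z)+2\delta<r<\vartheta(z')-2\delta$, then every geodesic $[z,z']$ passes within $2\delta$ of $\sigma(r)$.
\end{fact}

\begin{proof}
The point $\sigma(r)$ lies within $2\delta$ of some $w\in[x,z]\cup[z,z']\cup[z',y]$. If $w\in[x,z]$, then $d(x,z)\ge r-2\delta+d(w,z)$ and $d(z,y)\le d(z,w)+2\delta+D-r$. This gives $\vartheta(z)\ge r-2\delta$, which is excluded. The case $w\in[z',y]$ is symmetric.
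\end{proof}

\begin{fact}\label{fact:align}
Suppose that $(x,v)_u\le C$, $(u,y)_v\le C$ and $d(u,v)\ge2C+6\delta$. Then $u$ and $v$ lie within $C+5\delta$ of $[x,y]$, and
\[
d(x,y)\ge d(x,u)+d(u,v)+d(v,y)-4C-10\delta.
\]
\end{fact}

\begin{proof}
Apply Fact \ref{fact:cross} to $\sigma=[u,v]$ with $r=C+3\delta$ and with $r=d(u,v)-C-3\delta$. This gives the first claim. The second follows from $(x,v)_u\le C$ and $(x,y)_v\le C+5\delta$.
\end{proof}

\begin{fact}\label{fact:translate}
Let $\sigma:[0,D]\to X$ be a geodesic from $x$ to $y$, and let $g\in\Stab_A(x,y)$ with $A\ge\delta$. Then $g$ moves each point of $\sigma$ by at most $9A$. Moreover, there is $t(g)\in[-3A,3A]$ such that
\[
d\big(g\sigma(r),\sigma(r+t(g))\big)\le6\delta\qquad(20A\le r\le D-20A).
\]
\end{fact}

\begin{proof}
For $r\in[4A,D-4A]$, the point $g\sigma(r)$ is more than $2\delta$ away from $[x,gx]\cup[y,gy]$. So it lies within $2\delta$ of some $\sigma(r')$, and $|r'-r|\le A+2\delta\le3A$. Points within $4A$ of an endpoint move by at most $9A$. This proves the first claim.

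For the second, assume $D\ge40A$ and put $t(g):=(4A)'-4A$. If $20A\le r\le D-20A$, then $r'>(4A)'$. Thus $r'-(4A)'$ differs from $r-4A$ by at most $4\delta$.
\end{proof}

The next fact is the counting form of geometric separation (cf. \cite[Lemma 3.3]{Sis}, \cite[Lemma 3.1]{Choi}).

\begin{fact}\label{fact:count}
Let a finitely generated group $G$ act on $X$, with each generator moving $o\in X$ by at most $1$. Let $B(M)$ be the word ball of radius $M$, and fix a geodesic $[o,uo]$ for each $u\in B(M)$. Given $x,y\in X$, let $\Psi$ be the set of $g\in G$ such that $g[o,uo]$ passes within $C$ of both $x$ and $y$ for some $u\in B(M)$. Then
\[
\#\Psi\le(M+1)^2\cdot\#B(M)\cdot\#\Stab_{2C+1}(x,y),
\]
and $d(x,go)\le M+C$ for each $g\in\Psi$.
\end{fact}

\begin{proof}
For $g\in\Psi$, choose $u$ and two points of $[o,uo]$ within $C$ of $g^{-1}x$ and $g^{-1}y$. Record $u$ and the integer parts of the distances of these points from $o$. If $g$ and $g'$ have the same record, then $g'g^{-1}\in\Stab_{2C+1}(x,y)$. The last claim is immediate.
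\end{proof}

An isometry $c$ is \emph{loxodromic} if $\tau(c):=\lim_n d(o,c^no)/n>0$. It is \emph{WPD} if for each $A$ the set $\Stab_A(o,c^no)$ is finite for some $n$. Powers and conjugates of a WPD loxodromic element are WPD. An action is \emph{acylindrical} if for each $C$ there are $R(C)$ and $N(C)$ such that $\#\Stab_C(x,y)\le N(C)$ whenever $d(x,y)\ge R(C)$. A subgroup is \emph{non-elementary} if it contains two independent loxodromic elements. A group is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a hyperbolic space.

\begin{fact}\label{fact:acyl}
Let $G$ act acylindrically on a hyperbolic graph.
\begin{enumerate}
\item The numbers $\tau(c)$, for loxodromic $c\in G$, are bounded away from $0$ \cite[Lemma 2.2]{Bow}.
\item A loxodromic element $c$ lies in a unique maximal virtually cyclic subgroup, namely
\[
E(c)=\{g: gc^ng^{-1}=c^{\pm n}\textrm{ for some }n\ge1\}
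\]
\cite[Lemma 6.5, Corollary 6.6]{DGO}. Hence $E(gcg^{-1})=E(c)$ only if $g\in E(c)$, and two distinct subgroups of this form have finite intersection.
\item A subgroup containing a loxodromic element is virtually cyclic or non-elementary. An infinite normal subgroup of a non-elementary subgroup is non-elementary \cite[Theorem 1.1, Lemma 7.1]{Osin}.
\item If $G$ is non-elementary, it has a largest finite normal subgroup \cite[Theorem 2.24]{DGO}.
\end{enumerate}
\end{fact}

\begin{fact}[{\cite[Theorem 1.4]{Osin}}]\label{fact:osin}
Suppose that $c\in G$ is a WPD loxodromic element for some action on a hyperbolic space. Then $G$ has a hyperbolic Cayley graph, for a possibly infinite generating set, on which $G$ acts acylindrically and $c$ is loxodromic.
\end{fact}

\begin{fact}[{\cite[Theorem 1.4]{BF}}]\label{fact:BF}
There is an absolute constant $K_0$ with the following property. Let $S$ be a finite set of isometries of a $\delta$-hyperbolic space, and put $\mathcal{L}(S):=\inf_x\max_{s\in S}d(x,sx)$. Then some $a\in S\cup S^2$ satisfies $\tau(a)\ge\mathcal{L}(S)-K_0\delta$.
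\end{fact}

\section{Acylindricity and uniform barriers}\label{sec:barrier}

In this section and the next, $\Gamma$, $X$, $\mu$ and $\Mk$ are as in Theorem \ref{thm:general}. A constant is \emph{uniform} if it does not depend on $f\in\Mk$. When $f$ is understood, we do not distinguish a word from its image in $H_f$.

\begin{lem}\label{lem:scale}
There is a uniform integer $A_0\ge\delta$ such that each $f\in\Mk$ admits $o\in X$, $\Lambda\ge1$ and a word $a$ of length at most $A_0$ with
\[
d(o,so)\le\Lambda\ \textrm{ for every letter $s$},\qquad\tau(a)\ge\Lambda/A_0.
\]
\end{lem}

\begin{proof}
Let $S$ be the image of the set of letters. Put $\Lambda:=\mathcal{L}(S)+1$ and choose $o$ accordingly. If $\mathcal{L}(S)\ge2K_0\delta+1$, then Fact \ref{fact:BF} gives $a$ with $\tau(a)\ge\Lambda/2$. Otherwise $\Lambda$ is uniformly bounded. In that case take a loxodromic word of length at most $M_0$ and use Fact \ref{fact:acyl}(1).
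\end{proof}

Fix such $o$, $\Lambda$ and $a$ for each $f$, and put $d_f:=d/\Lambda$. Unless stated otherwise, we measure distances, Gromov products, translation lengths and coarse stabilizers in $d_f$.

For $A\ge\delta$, call $c\in\Gamma$ \emph{$A$-balanced} if $d_f(o,co)\le A$ and $\tau(c)\ge1/A$. Then $n\mapsto c^no$ is a quasi-geodesic whose constants depend only on $A$.

The rescaled actions need not be uniformly acylindrical, since $c$ may be a very large power. A standard commutator argument shows what survives the rescaling.

\begin{lem}\label{lem:commute}
There is a uniform $e\ge1$, and for each $A$ a uniform $n(A)$, such that the following holds. If $c$ is $A$-balanced and $n\ge n(A)$, then every $g\in\Stab_A(o,c^no)$ commutes with $c^e$.
\end{lem}

\begin{proof}
In this proof we use the original metric $d$. Put $R:=R(24\delta)$, $N:=N(24\delta)$ and $A':=NA\Lambda$. The elements $g$ and $c^j$, $0\le j\le N$, move both ends of $\sigma=[o,c^no]$ by at most $A'$. If $n\ge A(60NA+R)$, then $\sigma$ has length $D\ge n\Lambda/A\ge60A'+R$.

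Let $r\in\{30A',D-30A'\}$. By Fact \ref{fact:translate}, both $gc^j\sigma(r)$ and $c^jg\sigma(r)$ lie within $12\delta$ of $\sigma(r+t(g)+t(c^j))$. Hence the $N+1$ elements $g^{-1}c^{-j}gc^j$ move two points at distance at least $R$ by at most $24\delta$. Two of these elements coincide, so $g$ commutes with $c^j$ for some $1\le j\le N$. Take $e:=N!$.
\end{proof}

\begin{lem}\label{lem:indep}
There is a uniform $N_0$, and for each $A$ a uniform $Q(A)$, such that the following holds. Let $c$ and $c'$ be $A$-balanced, with $E(c)\ne E(c')$. Then:
\begin{enumerate}
\item $(c^mo,c'^{m'}o)_o\le Q(A)$ for all $m,m'\in\Z$;
\item at most $N_0$ elements of $\Gamma$ commute with both $c^e$ and $c'^e$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $r$ be the Gromov product. The points at distance $r$ from $o$ on $[o,c^mo]$ and $[o,c'^{m'}o]$ are $4\delta$-close. By stability of quasi-geodesics, there are $n,j\in\Z$ and $C=C(A)$ with
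\[
d_f(c^no,c'^jo)\le C,\qquad|n|\ge(r-C)/A.
\]
Then $c'\in\Stab_{A+2C}(o,c^no)$. If $|n|\ge n(A+2C)$, Lemma \ref{lem:commute} gives $c'\in E(c)$, and so $E(c')=E(c)$. Hence $r$ is uniformly bounded.

(2) These elements form a subgroup $Z$ of the finite group $E(c)\cap E(c')$. In the metric $d$, some orbit $Zx$ has diameter at most $6\delta$ \cite[Lemma III.$\Gamma$.3.3]{BH}. The same holds for $Zc^{en}x$ for every $n$. Taking $n$ large gives $\#Z\le N(6\delta)$.
\end{proof}

\begin{prop}\label{prop:barrier}
For each $q\ge1$ there are uniform constants $C_q\ge\delta$ and $T_q$ such that each $f\in\Mk$ admits words $b_1,\dots,b_q$ of exactly $T_q$ letters with the following properties.
\begin{enumerate}
\item[(B1)] Any two of the $2q$ points $b_j^{\pm1}o$ have Gromov product at most $C_q$ at $o$.
\item[(B2)] $1000C_q\le d_f(o,b_jo)\le2d_f(o,b_{j'}o)$ for all $j,j'$.
\item[(B3)] $\#\Stab_{1000C_q}(o,b_jo)\le N_0$ for all $j$.
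\end{enumerate}
\end{prop}

We call these words \emph{barriers}.

\begin{proof}
The subgroup $H_f\cap E(a)$ has infinite index in $H_f$. So there are words $y_1,\dots,y_{2q}$ of length at most $2q$ in distinct left cosets. The elements $c_l:=y_lay_l^{-1}$ are $A$-balanced for $A:=A_0+4q$, and the groups $E(c_l)$ are distinct. Put $Q:=Q(A)$, $C_q:=Q+2\delta$ and
\[
b_j:=c_{2j-1}^m\,c_{2j}^m,
\]
where $m$ is a large uniform integer. These words have even length at most $T_q:=2mA$. We pad them to this length with subwords $ss^{-1}$.

Write $c=c_{2j-1}$ and $c'=c_{2j}$. By Lemma \ref{lem:indep}, $(o,b_jo)_{c^mo}\le Q$. Hence
\[
(b_jo,c^mo)_o\ge m/A-Q,\qquad(b_j^{-1}o,c'^{-m}o)_o\ge m/A-Q.
\]
For large $m$, (B1) now follows from Lemma \ref{lem:indep}(1) and two applications of \eqref{eq:four}. Also, $d_f(o,b_jo)$ differs from $2d_f(o,a^mo)\ge2m/A$ by at most $8q+2Q$. This gives (B2).

Let $g\in\Stab_{1000C_q}(o,b_jo)$. The point $c^mo$ lies within $C_q$ of $[o,b_jo]$, so $g$ moves it by at most $9002C_q$ by Fact \ref{fact:translate}. For large $m$, Lemma \ref{lem:commute} shows that $g$ commutes with $c^e$ and that $c^{-m}gc^m$ commutes with $c'^e$. Thus $c^{-m}gc^m$ commutes with both $c^e$ and $c'^e$. Now (B3) follows from Lemma \ref{lem:indep}(2).
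\end{proof}

\section{Random walks and word geodesics}\label{sec:track}

Fix $f\in\Mk$. Let $W_t\in H_f$ be the product of $t$ independent $\mu$-distributed letters, and put $\rho_t:=d_f(o,W_to)$. Note that $|\rho_{t+1}-\rho_t|\le1$.

Say that a barrier $b$ is \emph{aligned} with $(x,y)\in X^2$ if
\[
(x,bo)_o\le2C_q\quad\textrm{and}\quad(b^{-1}o,y)_o\le2C_q.
\]
By (B1) and \eqref{eq:four}, all but at most two of the $q$ barriers are aligned with a given pair. If $b$ is aligned with $(x,y)$, then by Fact \ref{fact:align} the points $o$ and $bo$ lie within $7C_q$ of $[x,by]$, and
\begin{equation}\label{eq:gain}
d_f(x,by)-d_f(x,o)\ge0.9\,\big(d_f(o,bo)+d_f(o,y)\big).
\end{equation}

Put $p_q:=(\min_s\mu(s))^{T_q}$. A block of $T_q$ random letters can be sampled as follows. With probability $p_q$ the block is \emph{marked} and is a uniformly chosen barrier. Otherwise it is drawn from a suitable residual law. Given the marks and the unmarked blocks, the marked blocks are independent uniform barriers.

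Call a time $t$ \emph{$(R,J)$-isolated} if $\rho_s<\rho_t-R$ for all $0\le s\le t-J$, and $\rho_s>\rho_t+R$ for all $s\ge t+J$. The following is a uniform version of linear progress with exponential decay (cf. \cite{Sun}, \cite{FT}).

\begin{lem}\label{lem:progress}
For $R\ge0$ and $\eta>0$, there is a uniform $J$ such that each time $t$ is $(R,J)$-isolated with probability at least $1-\eta$.
\end{lem}

\begin{proof}
Take $q=10$ and let $\beta:=\min_jd_f(o,b_jo)\ge1000$. Let $b$ be a uniformly chosen barrier. By \eqref{eq:gain}, (B2) and the triangle inequality, all $x,y\in X$ satisfy
\begin{equation}\label{eq:mean}
\E\big[d_f(x,by)-d_f(x,o)\big]\ge0.72\big(\beta+d_f(o,y)\big)-0.2\big(2\beta+d_f(o,y)\big)\ge1.
\end{equation}

Write the product of $m$ blocks as $w_0b^{(1)}w_1\cdots b^{(l)}w_l$, where the $b^{(j)}$ are the marked blocks. Condition on the marks and the unmarked blocks, and apply \eqref{eq:mean} to the factors $b^{(j)}w_j$ in turn. We have $\E l=p_qm$, and $w_0$ has expected length at most $T_q/p_q$. So for a uniform $n_1=mT_q$ and every $x$, the variable $\Delta:=d_f(x,W_{n_1}o)-d_f(x,o)$ satisfies
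\[
\E\Delta\ge p_qm-T_q/p_q\ge1.
\]

Put $\kappa:=1/(2n_1^2)$. Since $|\Delta|\le n_1$, we get $\E e^{-\kappa\Delta}\le1-\kappa+\kappa^2n_1^2=1-\kappa/2$. This bound holds for every $x$, so it can be iterated. We obtain uniform $K,\kappa'>0$ with
\[
\Prob(\rho_{s'}-\rho_s\le R)\le Ke^{\kappa R-\kappa'(s'-s)}\qquad(s\le s').
\]
A union bound finishes the proof.
\end{proof}

Now fix a time $n$. For each value of $W_n$, choose a word geodesic $\gamma:\{0,\dots,|W_n|_f\}\to H_f$ from $1$ to $W_n$, and a geodesic $\sigma=[o,W_no]$ in $X$. Let $\vartheta$ be the level function of $\sigma$. For $r\in\mathbb{R}$ and $0\le t\le n$, define
\[
P(r):=\min\big\{p:\vartheta(\gamma(p)o)\ge\min(r,\rho_n)\big\},\qquad
\theta_t:=P\Big(\max_{s\le t}\rho_s\Big),\qquad
Z_t:=W_t^{-1}\gamma(\theta_t).
\]
The times $\theta_t$ are non-decreasing. We call $Z_t$ the \emph{offset} at time $t$.

\begin{prop}\label{prop:track}
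For each $\epsilon>0$ there is a uniform $K_\epsilon$ with the following property. Each $f\in\Mk$ admits a set $\Phi_f(\epsilon)\subseteq H_f$ of at most $K_\epsilon$ elements, each moving $o$ by at most $K_\epsilon$, such that
\[
\sum_{t=0}^n\Prob\big(Z_t\notin\Phi_f(\epsilon)\big)\le\epsilon n\qquad(n\ge K_\epsilon).
\]
\end{prop}

\begin{proof}
Put $\eta:=\epsilon/10$. We choose uniform constants in the following order.
\begin{itemize}
\item Take $q\ge2/\eta$, then $m$ with $(1-p_q)^m\le\eta$, and put $I:=mT_q$.
\item Let $J_1$ be given by Lemma \ref{lem:progress} for $(0,\eta)$, and put $R:=I+J_1+20C_q$.
\item Let $J\ge I$ be given by Lemma \ref{lem:progress} for $(2R,\eta)$, and put $M:=\lceil J/\eta\rceil$.
\end{itemize}
Call $t\in[J,n-J]$ \emph{good} if:
\begin{enumerate}
\item[(a)] $t$ is $(0,J_1)$-isolated and $(2R,J)$-isolated;
\item[(b)] for some $s\in[t,t+I-T_q]$, the $T_q$ letters after time $s$ form a barrier $b_j$ aligned with $(W_s^{-1}o,\,W_{s+T_q}^{-1}W_no)$;
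\item[(c)] $P(\rho_t+R)-P(\rho_t-R)\le M$.
\end{enumerate}

\emph{Most times are good.} Condition (a) fails with probability at most $2\eta$. For (b), consider the $m$ blocks after time $t$. With probability at least $1-\eta$, one of them is marked. The first marked block is a uniform barrier, conditionally on the marks and on all other letters. So (b) fails with probability at most $\eta+2/q\le2\eta$.

If $t$ satisfies (a) and $t'\ge t+J$, then $\rho_{t'}-R>\rho_t+R$, and thus $P(\rho_{t'}-R)\ge P(\rho_t+R)$. Sorting the times by their residues modulo $J$, we get
\[
\sum_{t\textrm{ satisfying (a)}}\big[P(\rho_t+R)-P(\rho_t-R)\big]\le J|W_n|_f\le Jn.
\]
Hence at most $\eta n$ times satisfy (a) but not (c). The expected number of $t\in[0,n]$ that are not good is therefore at most $2J+5\eta n$. This is at most $\epsilon n$ once $n\ge J/\eta$.

\emph{Good times have few possible offsets.} Let $t$ be good. By (a), $2R<\rho_t<\rho_n-2R$. Put $z:=\gamma(P(\rho_t-R))$ and $z':=\gamma(P(\rho_t+R))$. Then
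\[
\vartheta(zo)\le\rho_t-R+1,\qquad\vartheta(z'o)\ge\rho_t+R,\qquad u:=z^{-1}z'\in B(M).
\]
By (b), each of $W_so$ and $W_sb_jo$ lies within $7C_q$ of a point $\sigma(r)$, and $|r-\rho_t|\le I+7C_q$. By Fact \ref{fact:cross}, both lie within $9C_q$ of $z[o,uo]$. Therefore $W_s^{-1}z\in\Psi_j$, where $\Psi_j\subseteq H_f$ is the set of Fact \ref{fact:count} for $x=o$, $y=b_jo$ and $C=9C_q$. By (B3), the cardinality of $\Psi_j$ is uniformly bounded. So are the displacements of its elements.

Finally, (a) gives $\rho_t\le\max_{t'\le t}\rho_{t'}\le\rho_t+J_1$. So $\gamma(\theta_t)$ lies on $\gamma$ between $z$ and $z'$, and
\[
Z_t=(W_t^{-1}W_s)(W_s^{-1}z)\big(z^{-1}\gamma(\theta_t)\big)\in B(I)\cdot\bigcup_{j=1}^q\Psi_j\cdot B(M)=:\Phi_f(\epsilon).\qedhere
\]
\end{proof}

\section{Speed and quotients}\label{sec:tight}

In this section $G$ is a single group with a fixed finite generating set and word metric $d_G$. It acts acylindrically on a countable hyperbolic graph $Y$. We rescale $Y$ so that it is $\delta$-hyperbolic and each generator moves $o\in Y$ by at most $1$.

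A \emph{path} is a sequence in $G$ whose consecutive terms are equal or adjacent. Let $A\ge1$. A finite or infinite path $\alpha$ is \emph{$A$-directed} if
\[
(\alpha(p)o,\alpha(p')o)_{\alpha(0)o}\ge p/A-A\qquad(p\le p').
\]
Two paths $\alpha,\beta$ starting at $g$ are \emph{$A$-transverse} if $(\alpha(p)o,\beta(p')o)_{go}\le A$ for all $p,p'$. A vertex of a finite path is \emph{$A$-regular} if the two halves of the path issuing from it are $A$-directed and $A$-transverse.

The next lemma is a form of the geometric argument in \cite{MS} and \cite[Proposition 3.2]{Choi}.

\begin{lem}\label{lem:regular}
For each $A$ there is $R$ such that the following holds. If $w$ is a finite path and $\gamma$ is a word geodesic with the same endpoints, then every $A$-regular vertex of $w$ lies within $d_G$-distance $R$ of $\gamma$.
\end{lem}

\begin{proof}
Let $x,y\in Y$ be the orbit points of the two ends of $w$. Let $\vartheta$ be the level function of $\sigma=[x,y]$, and put $D:=d(x,y)$. Let $w(p_0)$ be $A$-regular, and put $v:=w(p_0)o$ and $r_0:=\vartheta(v)$. The identity $\vartheta(z)-r_0=(z,y)_v-(z,x)_v$ gives
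\[
|\vartheta(w(p)o)-r_0|\ge|p-p_0|/A-2A.
\]
For $0\le r<D$, let $P_w(r)$ and $P_\gamma(r)$ be the first times at which the two paths reach level at least $r$. For $r=D$, let them be the final times. The level at these times lies in $[r,r+1]$, so
\begin{equation}\label{eq:linear}
|P_w(r)-p_0|\le A|r-r_0|+3A^2.
\end{equation}

Put $\Delta:=R(8\delta+3)+13\delta$, where $R(\cdot)$ is the acylindricity function of $Y$, and $M:=\lceil3A\Delta\rceil$. We claim that there is $R_1$, independent of the paths, with the following property. If both paths take at most $M$ steps between their times for $r$ and for $r+\Delta$, then
\begin{equation}\label{eq:meet}
d_G\big(w(P_w(r)),\gamma(P_\gamma(r))\big)\le R_1.
\end{equation}
Translate so that these two vertices are $1$ and $g$. By Fact \ref{fact:cross}, there are $u,u'\in B(M)$ such that $[o,uo]$ and $g[o,u'o]$ both pass within $2\delta$ of $\sigma(r+4\delta)$ and of $\sigma(r+\Delta-3\delta)$. So $g[o,u'o]$ passes within $4\delta+1$ of two points of $[o,uo]$ that lie at integer distances from $o$ and are at least $\Delta-13\delta$ apart. There are finitely many such pairs of points. By acylindricity and Fact \ref{fact:count}, $g$ lies in a fixed finite set. This proves the claim.

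Call $r\in(\Delta\Z\cap[0,D])\cup\{D\}$ a \emph{meeting level} if \eqref{eq:meet} holds. Both $0$ and $D$ are meeting levels. Let $r_1\le r_0\le r_2$ be the meeting levels nearest to $r_0$ on either side, and put $s:=r_2-r_1$. By \eqref{eq:linear}, $w$ takes at most $As+6A^2$ steps between these levels. Since $\gamma$ is a geodesic, it takes at most $As+6A^2+2R_1$ steps.

There are at least $s/\Delta-3$ intervals $[r,r+\Delta]\subseteq(r_1,r_2)$ with $r\in\Delta\Z$. Each costs one of the two paths more than $M$ steps. Hence
\[
3As-3M\le M(s/\Delta-3)\le2As+12A^2+2R_1.
\]
This bounds $s$. Finally, $w(p_0)$ lies within $As+3A^2+R_1$ of $\gamma$.
\end{proof}

We now exhibit a positive density of shortcuts in the quotient, as in the strict inequalities of first passage percolation \cite{vdBK}.

\begin{prop}\label{prop:tight}
Let $\nu$ be a probability measure on $G$ with finite first moment. Suppose that the semigroup generated by its support is a non-elementary subgroup $K$. Let $N$ be a normal subgroup of $G$ such that $N\cap K$ is infinite. Then the projection of the $\nu$-random walk to $G/N$ has strictly smaller speed than the walk itself.
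\end{prop}

\begin{proof}
By Fact \ref{fact:acyl}(3), there is a loxodromic element $c\in N\cap K$. Repeating a word for $c$ gives a bi-infinite path through the powers of $c$. Denote its two halves issuing from $1$ by $\zeta^+$ and $\zeta^-$. Their orbits are quasi-geodesics in $Y$.

Let $\beta$ be a sample path of the $\nu$-random walk, and let $\alpha$ be an independent sample path of the walk with inverted increments. We turn them into paths by filling in each increment with a geodesic word, using one lazy step for a trivial increment. By \cite[Theorems 1.1 and 1.2]{MT}, both walks have positive drift in $Y$, and they converge to boundary points whose laws have no atoms.

Since $\nu$ has finite first moment, almost surely $\liminf_pd(o,\beta(p)o)/p>0$. So the Gromov products of consecutive points of $\beta$ grow linearly. For small $\varepsilon>0$, we have the standard chain inequality
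\[
e^{-\varepsilon(z_0,z_l)_o}\le2\sum_{j<l}e^{-\varepsilon(z_j,z_{j+1})_o}\qquad(l\ge1)
\]
(see the proof of \cite[Proposition III.H.3.21]{BH}). It shows that $\beta$ is almost surely $A$-directed for some $A$, and likewise for $\alpha$. Hence we can fix $A$ such that $\zeta^\pm$ are $A$-directed and, with probability at least $1/2$,
\begin{equation}\label{eq:event}
\begin{gathered}
\textrm{$\alpha$ and $\beta$ are $A$-directed,}\\
\textrm{$\alpha$ is $A$-transverse to $\zeta^+$, and $\beta$ is $A$-transverse to $\zeta^-$.}
\end{gathered}
\end{equation}

Assume \eqref{eq:event}, and let $l$ satisfy $d(o,c^lo)>2A+\delta$. Form a path $w$ from a reversed initial segment of $\alpha$, the segment of $\zeta^+$ from $1$ to $c^l$, and an initial segment of $c^l\beta$. We claim that $1$ and $c^l$ are $(4A+\delta)$-regular in $w$.

By symmetry it suffices to treat the vertex $1$. Put $v:=c^lo$, and let $z,z'$ be orbit points of $c^l\beta$. Since $(o,z)_v\le A$ and $(o,z')_v\le A$, we have
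\[
(v,z)_o\ge d(o,v)-A,\qquad(z,z')_o\ge d(o,v)+(z,z')_v-2A.
\]
Together with \eqref{eq:four}, these inequalities show that the forward half of $w$ is $(4A+\delta)$-directed. Next, $(\alpha(p)o,v)_o\le A$ while $(v,z)_o>A+\delta$. So \eqref{eq:four} gives $(\alpha(p)o,z)_o\le A+\delta$. This proves the claim.

Let $R$ be given by Lemma \ref{lem:regular} for $4A+\delta$. It does not depend on $l$. Fix $l$ as above with $d_G(1,c^l)>4R$, and fix $m$ with $p_0:=\nu^{*m}(c^l)>0$.

Let $(V_t)$ be the $\nu$-random walk, and let $\gamma$ be a word geodesic from $1$ to $V_n$. For $0\le t\le n-m$, let $E_t$ be the event that $V_t^{-1}V_{t+m}=c^l$ and that \eqref{eq:event} holds for the past seen from $V_t$ and the future seen from $V_{t+m}$. By independence, $\Prob(E_t)\ge p_0/2$.

On $E_t$, the geodesic $\gamma$ has a segment $\gamma_t$ whose endpoints lie within $R$ of $V_t$ and of $V_tc^l$. Its length exceeds $2R$. The images of its endpoints in $G/N$ are at distance at most $2R$. So the image of $\gamma_t$ can be shortened by at least $1$.

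The segment $\gamma_t$ lies within $R':=d_G(1,c^l)+3R$ of $V_t$. Choose $J$ with $J/A-A>2R'$. If $E_t$ holds and $t'\le t-J$, then $d_G(V_{t'},V_t)>2R'$, because the past is $A$-directed. Thus segments belonging to times at least $J$ apart are disjoint. It follows that
\[
\E\,d_G(1,V_n)-\E\,d_{G/N}(N,V_nN)\ge\frac{p_0(n-m)}{2J}.
\]
Divide by $n$ and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tight}]
Take $Y$ from Fact \ref{fact:osin}, and apply Proposition \ref{prop:tight} with $K=G$.
\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:proof}

Let $(f_i)$ be a sequence in $\Mk$. Write $H_i$, $|\cdot|_i$, $d_i$ and $o_i$ for the objects attached to $f_i$. Fix a non-principal ultrafilter $\omega$; ``almost all $i$'' refers to $\omega$. Put
\[
\ell_\infty:=\lim_\omega\ell(f_i)\in[0,1].
\]

Let $\widehat H$ be the group of sequences $g=(g_i)$, with $g_i\in H_i$ and $\sup_id_i(o_i,g_io_i)<\infty$, modulo equality for almost all $i$. The markings define a homomorphism $F\to\widehat H$. Its image $L$ is the limit group. For $g\in\widehat H$, put
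\[
\|g\|:=\lim_\omega|g_i|_i\in\Z_{\ge0}\cup\{\infty\}.
\]
There are finitely many words of each length. So $\|g\|$ is finite exactly when $g\in L$, and it is then the word length of $g$ in $L$.

We attach a speed to each coset $gL$; these cosets are the parallel routes of the introduction. Let $(W_t)$ be the $\mu$-random walk on $L$, and let
\[
K_g:=L\cap gLg^{-1}
\]
be the stabilizer of $gL$ in $L$. The process $W_t^{-1}gL$ is an irreducible Markov chain on the $L$-orbit of $gL$, and it preserves counting measure.

If $K_g$ has infinite index in $L$, put $\lambda(g):=\infty$. Otherwise, let $0=t_0<t_1<\cdots$ be the times at which $W_t\in K_g$. Then $t_1$ has mean $[L:K_g]$. Let $\nu_g$ be the law of $g^{-1}W_{t_1}g\in L$. It has finite first moment, since conjugation is Lipschitz on the finite-index subgroup $K_g$. Its support generates $g^{-1}K_gg$ as a semigroup. We put
\[
\lambda(g):=\frac{\textrm{speed of the $\nu_g$-random walk on $L$}}{[L:K_g]}
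=\lim_{j\to\infty}\frac{\|g^{-1}W_{t_j}g\|}{t_j}\quad\textrm{almost surely}.
\]
In particular, $\lambda(1)$ is the speed in $L$.

\begin{lem}\label{lem:route}
Let $g,g'\in\widehat H$, and let $\lambda'<\lambda(g)$ be a real number. Then
\[
\Prob\big(\|g^{-1}W_mg'\|\le\lambda'm\big)\to0\qquad(m\to\infty).
\]
\end{lem}

\begin{proof}
The norm is finite only if $W_m^{-1}gL=g'L$. Suppose that $K_g$ has infinite index. Then the chain has an infinite invariant measure, so it is not positive recurrent. Its transition probabilities therefore tend to $0$.

Now suppose that the index is finite. Let $t_j$ be the last return time up to $m$, and write
\[
g^{-1}W_mg'=(g^{-1}W_{t_j}g)\cdot(g^{-1}W_{t_j}^{-1}W_mg').
\]
The first factor lies in $L$ and has norm $\lambda(g)m+o(m)$ almost surely. The variables $m-t_j$ are tight. So, with probability as close to $1$ as we like, the second factor lies in a finite set independent of $m$. On that event, either the second factor has bounded norm or the product has infinite norm.
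\end{proof}

\begin{lem}\label{lem:upper}
Suppose that $K_g$ has finite index in $L$. Then for almost all $i$, the marking $f_i$ induces an epimorphism $\pi_i:L\to H_i$ such that
\begin{equation}\label{eq:conj}
\pi_i(g^{-1}xg)=g_i^{-1}\pi_i(x)g_i\qquad(x\in K_g).
\end{equation}
For these $i$,
\begin{equation}\label{eq:upper}
\ell(f_i)=\frac{\textrm{speed of the $(\pi_i)_*\nu_g$-random walk on $H_i$}}{[L:K_g]}\le\lambda(g).
\end{equation}
\end{lem}

\begin{proof}
Regard the kernel of $F\to L$ as a system of equations. Since $\Gamma$ is equationally noetherian, it is equivalent over $\Gamma$ to a finite subsystem. Almost every $f_i$ solves that subsystem, and hence factors through $L$.

Both sides of \eqref{eq:conj} are homomorphisms on $K_g$. For almost all $i$ they agree on a finite generating set, and so they agree everywhere. Conjugation by $g_i$ changes $|\cdot|_i$ by at most $2|g_i|_i$. Evaluating $\ell(f_i)$ along the times $t_j$ therefore gives the equality in \eqref{eq:upper}. The inequality holds because $\pi_i$ is $1$-Lipschitz.
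\end{proof}

\begin{prop}\label{prop:limit}
We have $\ell_\infty=\min_{g\in\widehat H}\lambda(g)$. In particular, the minimum is attained.
\end{prop}

\begin{proof}
By Lemma \ref{lem:upper}, $\ell_\infty\le\lambda(g)$ for every $g$. Suppose that the inequality is always strict.

Let $\Phi(\epsilon)$ be the ultraproduct of the sets $\Phi_{f_i}(\epsilon)$. By Proposition \ref{prop:track}, it is a finite subset of $\widehat H$. For almost all $i$, the $i$-th coordinates of its elements enumerate $\Phi_{f_i}(\epsilon)$. Choose $\beta\in(0,1]$ such that
\[
\lambda(g)>\ell_\infty+\beta\qquad\big(g\in\Phi(1/4)\big),
\]
and put $\epsilon:=\beta/24$.

By Lemma \ref{lem:route}, there are $m$ and a set $\mathcal{W}$ of words of length $m$, of probability at least $1-\epsilon$, such that all $w\in\mathcal{W}$ and $g'\in\Phi(\epsilon)$ satisfy
\[
\|g^{-1}wg'\|\ge
\begin{cases}
\ell_\infty m&\textrm{if }g\in\Phi(\epsilon),\\
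(\ell_\infty+\beta)m&\textrm{if }g\in\Phi(1/4).
\end{cases}
\]
These are finitely many lower bounds on integer-valued quantities. So for almost all $i$, they hold in $H_i$ with $|\cdot|_i$ and $\Phi_{f_i}$ in place of $\|\cdot\|$ and $\Phi$.

Fix such an $i$, and run the walk in $H_i$ up to time $n$, with the notation of Section \ref{sec:track}. Since $\gamma$ is a geodesic and $\gamma(\theta_t)=W_tZ_t$, we have
\[
\theta_{t+m}-\theta_t=\big|Z_t^{-1}(W_t^{-1}W_{t+m})Z_{t+m}\big|_i.
\]
Let $G_t$ be the event that $Z_t,Z_{t+m}\in\Phi_{f_i}(\epsilon)$ and that the $m$ letters after time $t$ form a word in $\mathcal{W}$. Let $G_t':=G_t\cap\{Z_t\in\Phi_{f_i}(1/4)\}$. By telescoping,
\[
m|W_n|_i\ge\sum_{t=0}^{n-m}(\theta_{t+m}-\theta_t)\ge m\sum_{t=0}^{n-m}\big(\ell_\infty\mathbf{1}_{G_t}+\beta\mathbf{1}_{G_t'}\big).
\]
Take expectations, divide by $mn$ and let $n\to\infty$. Proposition \ref{prop:track} gives
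\[
\ell(f_i)\ge(1-3\epsilon)\ell_\infty+(3/4-3\epsilon)\beta\ge\ell_\infty+\beta/2.
\]
This holds for almost all $i$, which contradicts the definition of $\ell_\infty$.
\end{proof}

Lemma \ref{lem:upper} and Proposition \ref{prop:limit} already give $\ell(f_i)\le\ell_\infty$ for almost all $i$. To make this inequality strict, we need a suitable action of $L$.

\begin{lem}\label{lem:limitAcyl}
If $K_g$ has finite index in $L$, then $L$ acts acylindrically on a countable hyperbolic graph on which $g^{-1}K_gg$ is non-elementary.
\end{lem}

\begin{proof}
The group $\widehat H$ acts on the ultralimit $(X_\omega,o)$ of the pointed spaces $(X,d_i,o_i)$. This space is geodesic and satisfies \eqref{eq:four}, so it is $4\delta$-hyperbolic.

Apply Proposition \ref{prop:barrier} with $q=1$, and write $C:=C_1\ge\delta$. Almost all $f_i$ have the same barrier word, which defines $b\in L$. In $X_\omega$ we have
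\[
(b^{-1}o,bo)_o\le C,\qquad d(o,bo)\ge1000C,\qquad\#\Stab_{999C}(o,bo)\le N_0,
\]
where the coarse stabilizer is taken in $\widehat H$. By the local-to-global principle for chains \cite[Lemmas 3.7 and 3.8]{Gou}, $b$ is loxodromic and $(o,b^no)_{b^jo}\le C+8\delta$ for $0\le j\le n$. So each $b^jo$ lies within $17C$ of $[o,b^no]$.

We check that $b$ is WPD. Let $A\ge4\delta$, let $n$ be large and put $j:=\lfloor n/2\rfloor$. Apply Fact \ref{fact:translate} to $[o,b^no]$, with $4\delta$ in place of $\delta$. Suppose that $x,x'\in\Stab_A(o,b^no)$ satisfy $|t(x)-t(x')|\le1$. Then $x^{-1}x'$ moves $b^jo$ and $b^{j+1}o$ by at most $34C+48\delta+1\le999C$. There are at most $N_0$ such elements. Since $t(\cdot)$ takes values in $[-3A,3A]$, the set $\Stab_A(o,b^no)$ is finite.

Some power $b^r$, $r\ge1$, lies in $K_g$. The element $g^{-1}b^rg\in g^{-1}K_gg$ is a WPD loxodromic element for $\widehat H$, and hence for $L$. By Fact \ref{fact:osin}, it is loxodromic for an acylindrical action of $L$ on a hyperbolic Cayley graph. Finally, $K_g$ maps onto a finite-index subgroup of some $H_i$, so it is not virtually cyclic. Fact \ref{fact:acyl}(3) finishes the proof.
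\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
If either assertion fails, there is a sequence $(f_i)$ in $\Mk$ with pairwise distinct kernels and non-increasing speeds. Then $\ell(f_i)\ge\ell_\infty$ for all $i$.

By Proposition \ref{prop:limit}, there is $g\in\widehat H$ with $\lambda(g)=\ell_\infty$. In particular, $K_g$ has finite index in $L$. Let $\pi_i$ be as in Lemma \ref{lem:upper}, and put $N_i:=\ker\pi_i$.

At most one $N_i$ is trivial, since the kernels of the $f_i$ are distinct. By Lemma \ref{lem:limitAcyl} and Fact \ref{fact:acyl}(4), $L$ has a largest finite normal subgroup, and almost every $\pi_i$ is injective on it. Hence $N_i$ is infinite for almost all $i$.

For these $i$, the group $N_i\cap K_g$ is infinite. By \eqref{eq:conj}, so is $N_i\cap g^{-1}K_gg$. Thus Proposition \ref{prop:tight} applies to $L$, $\nu_g$ and $N_i$. It shows that the inequality in \eqref{eq:upper} is strict. We obtain $\ell(f_i)<\lambda(g)=\ell_\infty$, a contradiction.
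\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Hyperbolic groups are equationally noetherian \cite{Sela}, \cite{RW}. The action of $\Gamma$ on a fixed locally finite Cayley graph $X$ is acylindrical.

Let $S$ generate a non-elementary subgroup. If $\mathcal{L}(S)>K_0\delta$, then $S\cup S^2$ contains a loxodromic element by Fact \ref{fact:BF}. Otherwise $S$ is conjugate into a fixed finite ball, which leaves finitely many cases. So there is a single $M_0$ for which $\Mk$ contains every marking with non-elementary image.

The simple random walk for $S$ arises from a marking with one basis element for each pair $\{s,s^{-1}\}\subseteq S$. The two corresponding letters have weight $1/\#S$ each if $s\ne s^{-1}$, and $1/(2\#S)$ each otherwise. For $\#S\le d$, only finitely many pairs $(k,\mu)$ occur. A finite union of well-ordered subsets of $\mathbb{R}$ is well-ordered, and two epimorphisms $F\to\Gamma$ with the same kernel differ by an automorphism of $\Gamma$. Both assertions now follow from Theorem \ref{thm:general}.
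\end{proof}

\end{document}
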